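\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\g}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\ii}{\mathfrak i}
\newcommand{\fC}{\mathfrak C}
\newcommand{\tW}{\widetilde W}
\newcommand{\lot}{\otimes^{\mathbf L}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\val}{\operatorname{val}}

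\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\LARGE\bf $T$-equivariant homology of affine Springer fibers and GKM theory without purity}
\bigskip

{\small
\begin{quote}
\noindent{\em Abstract.}
In 2004, Goresky, Kottwitz, and MacPherson computed the homology of an unramified affine Springer fiber from its one-dimensional torus orbits, assuming that this homology is pure. We compute it with no such assumption, for every reductive group and every regular unramified element. To each Levi subgroup we attach an explicit bimodule, defined by residue conditions on a graph. The equivariant homology is the homology of a derived tensor product of these bimodules, and the $\Tor$ degree records the weight filtration. We also obtain the ordinary homology, generators for the pure part, and a bound on the failure of purity that depends only on the rank. For $GL_n$, the image of localization is always a product of Haiman's ideals.
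\end{quote}}

\section{Introduction and Background}

The goal of this paper is to compute the homology of all unramified affine Springer fibers. These are infinite unions of projective varieties inside an affine flag variety, and a torus acts on them with isolated fixed points. They are therefore natural candidates for GKM theory \cite{GKM98}, which recovers equivariant topology from orbits of dimension at most one. Harada, Henriques, and Holm \cite{HHH} extended that theory to infinite complexes of even-dimensional cells, including the affine flag variety itself. Affine Springer fibers do not come with such cells, so a different argument is needed.

We first fix notation. Let $F=\C((t))$ and $\OO=\C[[t]]$. Let $G$ be a connected reductive group over $\C$ with simply connected derived group.\footnote{This loses nothing, since the connected components of an affine Springer fiber are unchanged by central isogeny.} Choose a maximal torus $T$, with cocharacter lattice $\Lambda$, roots $\Phi$ and Weyl group $W$, and put $\tW=\Lambda\rtimes W$. Let $I$ be the standard Iwahori subgroup and $\ii$ its Lie algebra. For regular $\gamma\in\ft(\OO)$, the affine Springer fibers are
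\[
Y_\gamma=\{gI\mid g^{-1}\cdot\gamma\in\ii\},\qquad
X_\gamma=\{gG(\OO)\mid g^{-1}\cdot\gamma\in\g(\OO)\}.
\]
Their $T$-fixed points are $\tW$ and $\Lambda$, respectively. We take coefficients in $\K=\overline{\mathbb Q}_\ell\cong\C$. We write $H_*^T$ for equivariant Borel--Moore homology, taken as a direct limit over projective subvarieties.

We now recall what is known. Goresky, Kottwitz, and MacPherson \cite{GKM04} conjectured that $H_i(X_\gamma)$ is pure of weight $-i$, and they computed the homology of $X_\gamma$ and $Y_\gamma$ under a purity hypothesis. They proved purity when all the valuations $\val\alpha(\gamma)$ are equal \cite{GKM06}. The homology in that case was studied by Kivinen \cite{Ki} and by Boixeda Alvarez and Losev \cite{BL}. Purity was also proved in the unramified case for $GL_3$ \cite{Lu} and $GL_4$ \cite{Ch}. Turner's formula for $GL_n$ \cite{Tu} assumes equivariant formality.

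Our answer is built from the following algebra. Let $S=H_T^*(pt)$, and let $Q$ be obtained from $S$ by inverting the roots. We give roots degree $-1$, so that degree $k$ corresponds to $H_{2k}$. Make $Q[\tW]$ a ring by the rule $wf=w(f)w$, where $\Lambda$ acts trivially on $Q$. Put $R=S[\Lambda]$. For a Levi subgroup $L\supseteq T$, put
\[
A_L=S[\tW_L]=R\rtimes W_L,\qquad \Delta_L=\prod_{\alpha\in\Phi_L^+}\alpha .
\]
For a root $\alpha$, let $W_\alpha\subset\tW$ be generated by the reflection $s_\alpha$ and the coroot $\alpha^\vee$. Define
\begin{equation}\label{eq:B}
B_L=\left\{\sum_w b_w\,w\in\Delta_L^{-1}A_L\ \left|\
\begin{array}{l}\sum_{w\in W_\alpha v}b_w\text{ has no pole along }\alpha=0,\\[2pt]
\text{for all }\alpha\in\Phi_L\text{ and }v\in\tW_L\end{array}\right.\right\}.
\end{equation}
This is a graded $A_L$-bimodule. It is the homology of a GKM graph whose edges of weight $\alpha$ form one infinite chain through each coset $W_\alpha v$.

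Given $\gamma$, let $L_j$ be the Levi subgroup whose roots are those with $\val\alpha(\gamma)\geq j$, and let $m$ be the largest root valuation. Thus $G=L_0\supseteq L_1\supseteq\dots\supseteq L_{m+1}=T$. Form the complex of graded $(R,A_G)$-bimodules
\begin{equation}\label{eq:cB}
\cB_\gamma=B_{L_m}\lot_{A_{L_m}}B_{L_{m-1}}\lot_{A_{L_{m-1}}}\cdots\lot_{A_{L_2}}B_{L_1}\lot_{A_{L_1}}A_G .
\end{equation}
Our main result, Theorem~\ref{th:main}, says that for every $G$ and $\gamma$,
\[
H_i^T(Y_\gamma)\cong\bigoplus_{2k+p=i}H_p(\cB_\gamma)_k,\qquad
H_i(Y_\gamma)\cong\bigoplus_{2k+p=i}H_p(\K\lot_S\cB_\gamma)_k,
\]
where the summand indexed by $(p,k)$ has weight $-2k$. In other words, graphs do determine the homology, provided that we use one graph for each power of $t$ and compose them in the derived sense.

Here is a simple example. For $G=SL_2$ and $\gamma=\operatorname{diag}(t,-t)$, the space $Y_\gamma$ is a chain of projective lines, and $\cB_\gamma=B_G$. For $G=GL_3$ and $\gamma=\operatorname{diag}(t^2,-t^2,t)$, we have $L_1=G$ and $L_2=GL_2\times GL_1$. Hence $H^T_*(Y_\gamma)=\Tor_*^{A_{L_2}}(B_{L_2},B_G)$.

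Several ideas in the proof come from earlier work. The bimodule $B_G$ appears in \cite{BL}. Gorsky, Kivinen, and Oblomkov \cite{GKO} relate $\gamma\mapsto t\gamma$ to a line bundle on a Coulomb branch, in parallel with the role of the full twist in \cite{GNR}. Our induction on depth is a sheaf-theoretic version of the descent used by DeBacker \cite{DeB} for invariant distributions. Related inductions were used by Tsai \cite{Ts} to stratify affine Springer fibers, and by Liu \cite{Liu} for Cherednik algebras. We rely on the sheaf theory of \cite{BKV} and the block decomposition of \cite{LY}.

The paper is arranged as follows. Section~\ref{se:gen} shows that one sheaf generates all the others we need. Section~\ref{se:main} computes the morphisms between these sheaves by localization and proves the main theorem. Section~\ref{se:mod} gives module generators and a uniform bound on weights. Section~\ref{se:ex} treats the affine Grassmannian, the group $GL_n$, and a ramified example.

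\section{The generation theorem for the affine Springer sheaf}\label{se:gen}

In this section we show that the sheaf whose fibers compute $H_*(Y_{t\gamma})$ can be built from the sheaf whose fibers compute $H_*(Y_\gamma)$. This is Theorem~\ref{th:gen}. The {\em thick subcategory} generated by a set of objects is the smallest one that contains them and is closed under shifts, cones, and direct summands.

We begin with a finite-dimensional lemma. Let $\theta$ be the automorphism of $G$ given by an element of finite order in $T$. Let $M=G^\theta$, which is connected, and let $V\subseteq\g$ be an eigenspace of $\theta$. Write $i:\cN\hookrightarrow V$ for the nilpotent cone of $V$.

Call $\mu\in\Lambda\otimes\mathbb Q$ {\em generic} if $\alpha(\mu)\neq0$ for the roots of $M$ and $\alpha(\mu)\neq\pm1$ for the weights of $V$. Such a $\mu$ determines a Borel subgroup $M_\mu\subseteq M$ and two $M_\mu$-stable subspaces
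\[
V_\mu^{+}=\bigoplus_{\alpha(\mu)>1}V_\alpha\subseteq\cN,\qquad V_\mu^-=\bigoplus_{\alpha(\mu)>-1}V_\alpha .
\]
Let $K_\mu^\pm$ be the push-forward of the dualizing sheaf along the proper map $[V_\mu^\pm/M_\mu]\to[V/M]$.

\begin{lemma}\label{le:finite}
For generic $\mu$, the complex $i^!K_\mu^-$ lies in the thick subcategory of $D^b_c([\cN/M])$ generated by the $K_\nu^+$, with $\nu$ generic.
\end{lemma}

\begin{proof}
Call a simple equivariant perverse sheaf on $\cN$ {\em principal} if a shift of it is a summand of some $K_\nu^+$. The $K^+_\nu$ are the spiral inductions from the torus in the sense of Lusztig and Yun. Their block decomposition \cite[Theorem 0.6]{LY} implies that $D^b_c([\cN/M])$ is the orthogonal direct sum of two subcategories, generated by the principal and the non-principal simple objects.\footnote{They treat simply connected semisimple groups. Adding a central torus that acts trivially preserves the vanishing of Ext groups.} So it is enough to show that $\RHom(i_*C,K_\mu^-)=0$ for every non-principal simple $C$. By adjunction and duality, this follows from
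\begin{equation}\label{eq:van}
H_c^*(V_\mu^-,C)=0 .
\end{equation}

For small $\nu$ we have $V_\nu^+=0$, so the skyscraper sheaf at the origin is principal. By orthogonality, the stalk of $C$ at the origin is zero. The origin is the only $T$-fixed point of $\cN$. The localization theorem therefore shows that $H^*_{c,T}(V_\mu^-,C)$ is a torsion $S$-module.

Next let $\C^*$ act on $V_\alpha$ with weight $N(\alpha(\mu)+1)$, for a sufficiently divisible $N>0$. These weights are non-zero, and $V_\mu^-$ is the attracting set of the origin. The sheaf $C$ is pure, and it is equivariant for this action because scaling along a nilpotent orbit is realized by a Jacobson--Morozov cocharacter. By Braden's theorem \cite{Br}, its hyperbolic localization $H_c^*(V_\mu^-,C)$ is pure. Hence the spectral sequence
\[
S\otimes H_c^*(V_\mu^-,C)\Longrightarrow H^*_{c,T}(V_\mu^-,C)
\]
degenerates, and its limit is a free $S$-module. A free torsion module is zero, which proves \eqref{eq:van}.
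\end{proof}

We now pass to loop groups, using the stable $\infty$-categories $\cD(\mathcal X)$ of $\ell$-adic sheaves from \cite[\S5]{BKV}. We need the following properties. Every map $f$ has a pullback $f^!$, which preserves the dualizing sheaf $\omega$. If $f$ is ind-fp-proper, then $f^!$ has a left adjoint $f_!$ satisfying base change. On a quotient stack of finite type, $\cD$ contains the usual constructible derived category. On a pro-finite-dimensional vector space such as $\ii$, the object $\omega$ is compact. Given a map $\mathcal Z\to\mathcal X$ and $P\in\cD(\mathcal X)$, we write $\Gamma(\mathcal Z,P)$ for $\RHom$ from $\omega_{\mathcal Z}$ to the $!$-pullback of $P$.

Let $\fC\subset\g(F)$ consist of the elements on which all invariant polynomials take values in $\OO$. Put $\cD_G=\cD([\fC/G(F)])$. For $d\geq0$, let $P_d\in\cD_G$ be the push-forward of $\omega$ along the ind-fp-proper map
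\[
[(t^{-d}\ii\cap\fC)/I]\longrightarrow[\fC/G(F)].
\]
The fiber of this map over $\gamma$ is $Y_{t^d\gamma}$. The object $\cS_G=P_0$ is the affine Grothendieck--Springer sheaf of \cite{BKV}.

\begin{theorem}\label{th:gen}
For every $d\geq 0$, the object $P_d$ lies in the thick subcategory $\langle\cS_G\rangle$ generated by $\cS_G$.
\end{theorem}

\begin{proof}
We interpolate between $t^{-d}\ii$ and $\ii$ with Moy--Prasad lattices. For $x\in\Lambda\otimes\mathbb R$ and $r\in\mathbb R$, let $\g_{x,r}$ be the closed span of the spaces $t^n\g_\alpha$ with $\alpha(x)+n\geq r$. Here we allow $\alpha=0$, with $\g_0=\ft$. Define $\g_{x,r+}$ using the strict inequality. Let $G_x$ be the parahoric subgroup with Lie algebra $\g_{x,0}$, and let
\[
p_{x,r}:[(\g_{x,r}\cap\fC)/G_x]\longrightarrow[\fC/G(F)]
\]
be the natural ind-fp-proper map.

Cut the half-space $r<0$ by the hyperplanes $\alpha(x)+n=0$, for $\alpha\in\Phi$, and $\alpha(x)+n=r$, for $\alpha\in\Phi\cup\{0\}$. The object $(p_{x,r})_!\omega$ depends only on the open chamber $c$ containing $(x,r)$, and we call it $P(c)$. Each $P_d$ has this form: take $x$ inside the fundamental alcove and $r$ slightly less than $-d$.

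Let $r(c)\le 0$ be the supremum of $r$ on $c$. The arrangement is locally finite and periodic, so these numbers form a discrete set. We prove that $P(c)\in\langle\cS_G\rangle$ by descending induction on $r(c)$.

Choose a rational point $(x,r)$ in the closure of $c$ with $r=r(c)$. The reductive quotient $M$ of $G_x$ and the space $V=\g_{x,r}/\g_{x,r+}$ are as in Lemma~\ref{le:finite}, with $\theta=\exp(2\pi\sqrt{-1}\,x)$. Let
\[
\pi:[(\g_{x,r}\cap\fC)/G_x]\longrightarrow[V/M]
\]
be the projection, and consider the exact functor $\Psi=(p_{x,r})_!\pi^!$.

For generic $\mu$ and small $\epsilon>0$, the group $G_{x+\epsilon\mu}$ is the preimage of $M_\mu$. The lattice $\g_{x+\epsilon\mu,\,r\pm\epsilon}$ is the preimage of $V_\mu^\pm$. Base change therefore gives
\begin{equation}\label{eq:Psi}
\Psi(K_\mu^\pm)\cong(p_{x+\epsilon\mu,\,r\pm\epsilon})_!\,\omega .
\end{equation}
Since $r$ is the supremum on $c$, the chamber $c$ contains a point $(x+\epsilon\mu,r-\epsilon)$. Thus $P(c)=\Psi(K_\mu^-)$. There are two cases.

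\begin{claim}
If $r=0$, then $P(c)\in\langle\cS_G\rangle$.
\end{claim}

\noindent Here $V=\operatorname{Lie}M$, and $V_\mu^-$ contains $\operatorname{Lie}M_\mu$. Precup and Sommers \cite{PS} proved that, for any such Borel-stable subspace, the push-forward $K_\mu^-$ is a direct sum of shifts of summands of the Grothendieck--Springer sheaf of $M$. By base change, $\Psi$ sends the latter sheaf to $\cS_G$. \hfill$\diamondsuit$

\begin{claim}
If $r<0$, then $P(c)$ lies in the thick subcategory generated by the $P(c')$ with $r(c')>r$.
\end{claim}

\noindent Let $v\in\g_{x,r}\cap\fC$, and let $h$ be a homogeneous invariant polynomial of degree $e>0$. The value of $h$ on the image of $v$ in $V$ is the coefficient of $t^{er}$ in $h(v)$. This coefficient is zero because $er<0$. So $\pi$ factors through $[\cN/M]$, and $\Psi$ factors through $i^!$. By Lemma~\ref{le:finite}, $P(c)$ lies in the thick subcategory generated by the objects $\Psi(K_\nu^+)$. By \eqref{eq:Psi}, each of these is $P(c')$ for a chamber $c'$ containing a point $(x+\epsilon\nu,r+\epsilon)$. \hfill$\diamondsuit$

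\medskip
The two claims complete the induction.
\end{proof}

We also need to pass from $G$ to a Levi subgroup. Let $s\in\ft$ have centralizer $L$, and put $I_L=I\cap L(F)$. The formula $\delta\mapsto s+t\delta$ defines a map
\[
f_s:[\fC_L/L(F)]\longrightarrow[\fC_G/G(F)].
\]
Let ${}^LW$ be the set of $v\in W$ with $v^{-1}\Phi_L^+\subseteq\Phi^+$. It is a set of representatives for $W_L\backslash W$.

\begin{lemma}\label{le:levi}
For $\delta\in\fC_L$ we have $Y^G_{s+t\delta}=\coprod_{v\in{}^LW}Y^L_{t\delta}\cdot v$. The object $f_s^!\cS_G$ is a direct sum of copies of $P_1\in\cD_L$, indexed by ${}^LW$. In particular $f_s^!\cS_G\in\langle\cS_L\rangle$.
\end{lemma}

\begin{proof}
Let $U$ be the unipotent radical of a parabolic subgroup with Levi factor $L$. By the Iwasawa decomposition, each point of $G(F)/I$ is $luvI$ with $l\in L(F)$, $u\in U(F)$ and $v\in{}^LW$. Put $\xi=l^{-1}\cdot(s+t\delta)$. The point lies in $Y^G_{s+t\delta}$ exactly when $u^{-1}\cdot\xi\in v\cdot\ii$.

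Suppose that it does. Taking the component in $\fl(F)$ gives $\xi\in\ii_L$, that is, $lI_L\in Y^L_{t\delta}$. The eigenvalues of $\operatorname{ad}\xi$ on $\fu(F)$ are units, since they reduce to the non-zero numbers $\alpha(s)$. So $\operatorname{ad}\xi$ is bijective on the lattice $\fu(F)\cap v\cdot\ii$, and on each of its graded pieces for the center of $L$. Induction along the central series of $U$ now gives $u\in vIv^{-1}$. This proves one inclusion, and the other is clear.

The same argument works over every algebraically closed extension of $\C$. Thus the family on the right is a closed subfamily of the one on the left with the same geometric points, and the two dualizing sheaves have the same push-forward. The last assertion follows from Theorem~\ref{th:gen}.
\end{proof}

\section{The GKM theorem for affine Springer fibers}\label{se:main}

We now turn Theorem~\ref{th:gen} into a formula. Fix a regular element $\gamma_0\in\ft$ with rational coordinates. We first compute the basic example. It has even-dimensional cells, so ordinary GKM theory applies. The result is known \cite{GKM04,BL}, and we recall the argument to fix conventions.

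\begin{lemma}\label{le:B}
Localization identifies $H_*^T(Y^L_{t\gamma_0})$ with $B_L\subset Q[\tW_L]$.
\end{lemma}

\begin{proof}
The Schubert cells meet $Y^L_{t\gamma_0}$ in affine spaces \cite{GKM06}. So its equivariant homology is a free $S$-module, and equals the intersection of its localizations at primes of height one. At a prime not generated by a root of $L$, only the fixed points contribute.

At the prime $(\alpha)$, we may replace the space by the fixed locus of $(\ker\alpha)^\circ$. This is a disjoint union of affine Springer fibers for $SL_2$. Each is a chain of projective lines of weight $\pm\alpha$, whose fixed points form one coset $W_\alpha v$. The homology of such a chain is spanned by the fixed points $w$ and by the elements $\alpha^{-1}(w-w')$, with $w$ and $w'$ adjacent. This span consists of the combinations with simple poles whose residues add up to zero, as in \eqref{eq:B}.
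\end{proof}

A regular element $\delta\in\ft(\OO)$ defines a map $BT\to[\fC/G(F)]$, and hence an exact functor $\Gamma_\delta(P)=\Gamma(BT,P)$ on $\cD_G$. By base change, $\Gamma_\delta(\cS_G)$ computes $H^T_*(Y_\delta)$. After tensoring with $Q$, this homology becomes $Q[\tW]$.

The next lemma computes morphisms of sheaves in terms of fixed points.

\begin{lemma}\label{le:hom}
Let $(L,P)$ be either $(G,\cS_G)$, or $(L,f_s^!\cS_G)$ with $s$ and $L$ as in Lemma~\ref{le:levi}. For each $\phi\in H^*\RHom(\cS_L,P)$ there is an element $c(\phi)\in Q[\tW]$ with the following property. For every $\delta\in\ft(\OO)$ that is regular for $L$, the map $Q[\tW_L]\to Q[\tW]$ induced by $\Gamma_\delta(\phi)$ is right multiplication by $c(\phi)$. Moreover, $c$ is an isomorphism onto $A_G$ in the first case, and onto
\[
\bigoplus_{v\in{}^LW}B_Lv=B_L\otimes_{A_L}A_G
\]
in the second.
\end{lemma}

\begin{proof}
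By adjunction, $\RHom(\cS_L,P)=\Gamma([\ii_L/I_L],P)$. In both cases $P$ is a finite sum of objects $P_d\in\cD_L$, with $d=0$ or $1$. The pullback of $P_d$ to $\ii_L$ is the push-forward of $\omega$ from the union, over $w\in\tW_L$, of the spaces
\[
Z_w=\{(gI_L,\xi)\mid gI_L\in I_LwI_L/I_L,\ \ \xi\in\ii_L\cap g\cdot t^{-d}\ii_L\}.
\]
Each finite union of these is pulled back from a variety over a finite-dimensional quotient of $\ii_L$.

\begin{claim}\label{cl:fin}
Every class in $\Gamma([\ii_L/I_L],P_d)$ comes from a finite closed union of the $Z_w$.
\end{claim}

\noindent The space $Z_w$ is a vector bundle over a Schubert cell. Its relative dimension $e_w$ over $\ii_L$ is the length of $w$ minus the codimension of $\ii_L\cap w\cdot t^{-d}\ii_L$ in $\ii_L$. A pair of roots $\pm\alpha$ contributes $\min(n_\alpha,d)$ to $e_w$, where $n_\alpha$ is the number of $\alpha$-walls crossed by $w$. Hence $0\le e_w\le d|\Phi_L^+|$.

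The contribution of $Z_w$ to $\Gamma(\ii_L,P_d)$ is one-dimensional, in degree $-2e_w$. So the complexes attached to finite closed unions are uniformly bounded. The functor $\Gamma(\ii_L,-)$ commutes with their colimit because $\omega$ is compact. Taking $I_L$-equivariant sections commutes with filtered colimits of uniformly bounded complexes, and the claim follows. \hfill$\diamondsuit$

\begin{claim}
The element $c(\phi)$ exists.
\end{claim}

\noindent Restrict $\phi$ to $[\ft(\OO)/T]$. By Claim~\ref{cl:fin}, we obtain an equivariant Borel--Moore class on a variety over $\ft(\OO/t^N)$, for some $N$. The fixed locus of this variety is the product of $\ft(\OO/t^N)$ with a finite subset of $\tW$. After inverting the roots, the class is therefore a combination of the fundamental classes of these components. Its restriction to $\delta$ is an element $c(\phi)=\sum_v c_v v$ that does not depend on $\delta$.

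By the adjunction above, this restriction is the image of the fixed point $1$ under $\Gamma_\delta(\phi)$. For $w\in\tW_L$, translation by a representative of $w$ identifies the fibers over $w^{-1}\cdot\delta$ and $\delta$. On localized homology it sends $bv$ to $w(b)wv$. So $\Gamma_\delta(\phi)$ sends $w$ to $\sum_v w(c_v)wv=w\,c(\phi)$. Since $\Gamma_\delta(\phi)$ is $S$-linear, it is right multiplication by $c(\phi)$. \hfill$\diamondsuit$

\begin{claim}
For $P'\in\langle\cS_L\rangle$, restriction $\Gamma([\ii_L/I_L],P')\to\Gamma_{\gamma_0}(P')$ is an isomorphism.
\end{claim}

\noindent Both sides are exact functors of $P'$, so we may take $P'=\cS_L$. Then $d=0$ and $e_w=0$. The fiber of $Z_w\to\ii_L$ over $\gamma_0$ is the single point $wI_L$. The map is \'etale there, because $\operatorname{ad}\gamma_0$ is invertible on $\ii_L/(\ii_L\cap w\cdot\ii_L)$. Thus $Z_w$ contributes a free $S$-module of rank one to each side, and its fundamental class restricts to the class of that point. Induction on the Bruhat order, together with Claim~\ref{cl:fin}, proves the claim. \hfill$\diamondsuit$

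\medskip
By Lemma~\ref{le:levi}, the last claim applies to $P$. In the first case it identifies $H^*\RHom(\cS_L,P)$ with $H^T_*(Y_{\gamma_0})=A_G$. In the second it gives $H_*^T(Y^G_{s+t\gamma_0})$, which is $\bigoplus_v B_Lv$ by Lemmas~\ref{le:levi} and~\ref{le:B}. In both cases the identification is the map $c$.
\end{proof}

The lemma shows that $c$ turns composition into multiplication in $Q[\tW]$, in the reverse order. In particular, $A_G$ acts on the right on the homology of each affine Springer fiber. The ring $R$ acts on the left on $H_*^T(Y_\gamma)$, through the centralizer of $\gamma$.

\begin{theorem}\label{th:main}
Let $\gamma\in\ft(\OO)$ be regular, and let $\cB_\gamma$ be the complex \eqref{eq:cB}. The groups $H_*^T(Y_\gamma)$ and $H_*(Y_\gamma)$ have only even weights, and there are isomorphisms
\begin{align*}
\operatorname{gr}^W_{-2k}H^T_{2k+p}(Y_\gamma)&\cong H_p(\cB_\gamma)_k,\\
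\operatorname{gr}^W_{-2k}H_{2k+p}(Y_\gamma)&\cong H_p(\K\lot_S\cB_\gamma)_k
\end{align*}
for all $p,k\in\Z$. They respect the actions of $R$ and $A_G$, and the weight filtrations split compatibly with these actions.
\end{theorem}

\begin{proof}
The space $Y_\gamma$ is covered by the $\Lambda$-translates of a finite union of Schubert cells that depends only on the root valuations \cite{KL}. So it is unchanged if we truncate $\gamma$ at a high power of $t$. We may therefore assume that $\gamma=\sum_js_jt^j$ is a polynomial, with coefficients defined over a finitely generated field $k_0\subset\C$.

Put $\gamma_{(j)}=\sum_{i\geq j}s_it^{i-j}$. This element is regular for $L_j$. The centralizer of $s_j$ in $L_j$ is $L_{j+1}$, and $\gamma_{(j)}=s_j+t\gamma_{(j+1)}$. Write $\cS_j=\cS_{L_j}$ and $\Gamma_j=\Gamma_{\gamma_{(j)}}$, so that $\Gamma_j=\Gamma_{j+1}\circ f_{s_j}^!$. Define
\[
\mathcal A_j=\RHom(\cS_j,\cS_j)^{\mathrm{op}},\qquad
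\mathcal M_{j+1}=\RHom(\cS_{j+1},f_{s_j}^!\cS_j).
\]
Then $\mathcal M_{j+1}$ is an $(\mathcal A_{j+1},\mathcal A_j)$-bimodule. By Lemma~\ref{le:hom}, the cohomology of $\mathcal A_j$ is the ring $A_{L_j}$. The cohomology of $\mathcal M_{j+1}$ is the bimodule $B_{L_{j+1}}\otimes_{A_{L_{j+1}}}A_{L_j}$.

For $P\in\cD_{L_{j+1}}$, consider the evaluation map
\begin{equation}\label{eq:ev}
\Gamma_{j+1}(\cS_{j+1})\lot_{\mathcal A_{j+1}}\RHom(\cS_{j+1},P)\longrightarrow\Gamma_{j+1}(P).
\end{equation}
It is an isomorphism for $P=\cS_{j+1}$, and hence for every $P\in\langle\cS_{j+1}\rangle$. By Lemma~\ref{le:levi}, we may take $P=f_{s_j}^!\cS_j$. The map is natural in $P$, so it is then $\mathcal A_j$-linear. Iterating gives
\begin{equation}\label{eq:dg}
\Gamma_\gamma(\cS_G)\cong\Gamma_{m+1}(\cS_T)\lot_{\mathcal A_{m+1}}\mathcal M_{m+1}\lot_{\mathcal A_m}\cdots\lot_{\mathcal A_1}\mathcal M_1 .
\end{equation}
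The first factor has cohomology $R=A_T$.

Compute the right side of \eqref{eq:dg} by the iterated bar construction, and filter it by total bar length. This filtration is exhaustive and bounded below, so its spectral sequence converges. The $E^1$ page is the iterated bar complex of the cohomology rings and bimodules. Now $B_T=R$, and $A_{L_j}$ is free over $A_{L_{j+1}}$. So this bar complex computes $\cB_\gamma$, and we obtain
\begin{equation}\label{eq:ss}
E^2_{p,2k}=H_p(\cB_\gamma)_k\Longrightarrow H^T_{2k+p}(Y_\gamma),
\end{equation}
with zero in the odd rows.

Everything above is defined over $k_0$, so $\operatorname{Aut}(\C/k_0)$ acts on \eqref{eq:ss} by transport of structure. The maps $c$ of Lemma~\ref{le:hom} are equivariant embeddings into $Q[\tW]$. On the degree $k$ part of $Q[\tW]$, the group acts by $\chi^k$, where $\chi$ is the $\ell$-adic cyclotomic character. It therefore acts on $E^2_{p,2k}$ by $\chi^k$. The character $\chi$ has infinite order, and every differential from $E^2$ onward changes $k$. Hence the spectral sequence degenerates.

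It follows that $H_i^T(Y_\gamma)$ has a Galois-stable filtration whose graded pieces are the groups $H_{i-2k}(\cB_\gamma)_k$, with action $\chi^k$. Such a piece has weight $-2k$ \cite{De}. The eigenspaces of one automorphism $\sigma$, with $\chi(\sigma)$ of infinite order, split this filtration. The elements of $R$ and $A_G$ act on the spectral sequence and are eigenvectors for $\sigma$, so they respect the splitting.

For ordinary homology, replace $\Gamma_j$ throughout by the non-equivariant $!$-fiber at $\gamma_{(j)}$. The only change is that the first factor in \eqref{eq:dg} has cohomology $\K[\Lambda]=\K\otimes_SR$. Then the $E^2$ page is the homology of $\K\lot_S\cB_\gamma$, and the rest of the argument is the same.
\end{proof}

\section{Module generators of $H_*^T(Y_\gamma)$}\label{se:mod}

The closures of the cells in Lemma~\ref{le:B} give a canonical $S$-basis $\{b^L_w\}_{w\in\tW_L}$ of $B_L$. Products of these classes generate the {\em pure part} of $H_*^T(Y_\gamma)$, by which we mean the sum over $i$ of the subspaces of weight $-i$ in $H_i^T(Y_\gamma)$.

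\begin{corollary}\label{co:pure}
The pure part of $H^T_*(Y_\gamma)$ is the ordinary tensor product
\[
B_{L_m}\otimes_{A_{L_m}}\cdots\otimes_{A_{L_2}}B_{L_1}\otimes_{A_{L_1}}A_G .
\]
It is generated over $S$ by the classes $b^{L_m}_{w_m}\otimes\dots\otimes b^{L_1}_{w_1}\otimes v$, with $w_j\in\tW_{L_j}$ and $v\in W$. The localization map $H_*^T(Y_\gamma)\to Q[\tW]$ is given on the pure part by multiplication, and its image is the product $B_{L_m}\cdots B_{L_1}A_G$.
\end{corollary}

\begin{proof}
The first statement is the case $p=0$ of Theorem~\ref{th:main}. The second follows by moving coefficients to the left across the tensor signs. A pure tensor enters the homology through the evaluation maps \eqref{eq:ev}, and by Lemma~\ref{le:hom} each of these localizes to right multiplication. The summands with $p>0$ localize to zero, since $Q[\tW]$ is pure.
\end{proof}

The dimension of $Y_\gamma$ is unbounded as $\gamma$ varies. The number of weights that can occur in a given degree is not.

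\begin{corollary}\label{co:bound}
Let $n=\dim T$. For every regular $\gamma\in\ft(\OO)$, the weights of $H_i(Y_\gamma)$ lie between $-i$ and $-i+2n^2$. The homology of $Y_\gamma$ is pure if and only if $H_p(\K\lot_S\cB_\gamma)=0$ for all $p>0$.
\end{corollary}

\begin{proof}
The criterion is immediate from Theorem~\ref{th:main}. For the bound, apply that theorem to the group $L$ and the element $t^d\gamma_0$. Its affine Springer fiber is paved by affine spaces \cite{GKM06}. So the $d$-fold derived tensor power of $B_L$ over $A_L$ is an ordinary bimodule.

Group together the equal Levi subgroups in \eqref{eq:cB}. There remain at most $n$ bimodules, followed by the free module $A_G$. Each ring $A_L=R\rtimes W_L$ has global dimension $2n$, and $S$ has global dimension $n$. Hence $H_p(\K\lot_S\cB_\gamma)$ vanishes for $p>2n(n-1)+n$.
\end{proof}

\begin{remark}
Since $B_L\subseteq\Delta_L^{-1}A_L$, all the bimodules in \eqref{eq:cB} are finitely generated over the commutative ring $R$. For a given $\gamma$, the homology and its weights can therefore be found from finitely many free resolutions. We do not determine here for which $\gamma$ the groups with $p>0$ vanish.
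\end{remark}

\section{Grassmannians and flag varieties}\label{se:ex}

\subsection{The affine Grassmannian}

Let $e=|W|^{-1}\sum_{w\in W}w\in A_G$. The left module $A_Ge$ is $R$ with its natural action.

\begin{corollary}\label{co:gr}
Theorem~\ref{th:main} and Corollaries~\ref{co:pure} and~\ref{co:bound} hold for $X_\gamma$, with the last factor $A_G$ replaced by $R$ and with no right action.
\end{corollary}

\begin{proof}
The group $W$ acts on the Grothendieck--Springer sheaf of $\g$, and the invariants are $\omega_\g$. Apply the functor $\Psi$ from the proof of Theorem~\ref{th:gen}, with $(x,r)=(0,0)$. We obtain an action of $W$ on $\cS_G$, and the fibers of the invariant summand compute the homology of $X_\gamma$. Over $\gamma_0$ the action is by deck transformations, so $c$ identifies it with the action of $W\subset A_G$. Thus $H_*^T(X_\gamma)=H_*^T(Y_\gamma)e$, and likewise for ordinary homology.
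\end{proof}

\subsection{The general linear group}

Let $G=GL_n$, so that $R=\K[x_1^{\pm1},\dots,x_n^{\pm1},y_1,\dots,y_n]$. For a Levi subgroup $L$, put
\[
J_L=\bigcap\,(x_a-x_b,\ y_a-y_b)\subseteq R,
\]
where the intersection runs over the pairs $a<b$ in the same block of $L$.

\begin{corollary}\label{co:gl}
For every regular $\gamma\in\ft(\OO)$, the image of $H_*^T(X_\gamma)$ in $Q[\Lambda]$ is
\[
\prod_{a<b}(y_a-y_b)^{-\val(\gamma_a-\gamma_b)}\cdot J_{L_1}J_{L_2}\cdots J_{L_m}.
\]
\end{corollary}

\begin{proof}
By Corollary~\ref{co:gr}, the image is $B_{L_m}\cdots B_{L_1}\cdot R$. The same corollary shows that $B_L\cdot R=H_*^T(X^L_{t\gamma_0})$, and this equals $\Delta_L^{-1}J_L$ by \cite{Ki}. Haiman \cite{Ha} proved that $J_L$ is generated by its $W_L$-alternating elements. Hence $B_L\cdot R=R\,C_L$, where $C_L$ consists of those elements divided by $\Delta_L$.

The elements of $C_L$ are $W_L$-invariant. Multiplication by them therefore commutes with the action of $B_{L'}$, for every $L'\subseteq L$. By induction on $j$,
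\[
B_{L_j}\cdots B_{L_1}\cdot R=R\,C_{L_j}\cdots C_{L_1}.
\]
Taking $j=m$ gives the result.
\end{proof}

Assuming equivariant formality, Turner \cite{Tu} identified this homology with an intersection of powers of the ideals $(x_a-x_b,y_a-y_b)$. He conjectured that the intersection is a product of the ideals $J_L$, and proved this for $n=3$. Corollary~\ref{co:gl} shows that the product gives the image of localization for all $n$, with no hypothesis.

\subsection{A ramified example}

The evaluation map \eqref{eq:ev} is an isomorphism for any exact functor in place of $\Gamma_{j+1}$. Take the $!$-fiber at an arbitrary regular semisimple $\delta\in\fC$, ramified or not. We obtain a spectral sequence
\[
\Tor_p^{A_G}\big(H_*(Y_\delta),B_G\big)\Longrightarrow H_*(Y_{t\delta}).
\]

As a check, let $G=SL_2$, and let $\delta$ have eigenvalues $\pm t^{1/2}$. Then $Y_\delta$ is a point, and its homology is the trivial module. By \eqref{eq:B}, we have $B_G=\alpha^{-1}\mathfrak a$, where $\mathfrak a$ is the kernel of the augmentation $A_G\to\K$. The factor $\alpha^{-1}$ twists the left action by the sign character, so we need $\Tor^{A_G}_*(\mathrm{sgn},\mathfrak a)$.

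The Koszul complex shows that $\Tor_p^{A_G}(\mathrm{sgn},\K)$ has dimension $2$ for $p=1$, and vanishes otherwise. It follows that $\Tor_*^{A_G}(\K,B_G)$ is concentrated in $p=0$. It has one class of degree $0$ and two of degree $1$. This is the homology of $Y_{t\delta}$, which consists of two projective lines meeting at a point.

\end{document}
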